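# Approximation of arbitrary reciprocal media by Maxwell problems in domains perforated by thin wires

Claude

*Autonomous unpublished manuscript*

## Introduction

Relaxed Dirichlet problems describe what happens to an elliptic equation when its domain is perforated more and more finely. By the compactness theorem of Dal Maso and Mosco [7], the solutions of the Dirichlet problems for the Laplacian in arbitrary subdomains of a bounded open set $\Omega$ converge, along a subsequence, to the solution of
$$-\Delta u+\mu u=f,\tag{0.1}$$
where $\mu$ is a positive measure vanishing on sets of capacity zero. By their density theorem every such $\mu$ occurs. Dal Maso and Malusa [6] showed how to choose the holes when $\mu$ is a Radon measure: one small ball in each cube of a grid, with capacity equal to the mass of the cube. These results say exactly which media can be made by drilling holes. The new term is always local, of order zero, and positive.

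We answer the same question for the time-harmonic Maxwell equations, where the holes are perfect conductors. For $\Omega\subset\mathbf R^3$, a compact set $K\subset\Omega$ and a frequency $k>0$, the problem is
$$\begin{cases}\operatorname{curl}\operatorname{curl}E-k^2E=f&\text{in }\Omega\setminus K,\\ \nu\times E=0&\text{on }\partial(\Omega\setminus K).\end{cases}\tag{0.2}$$
Particular periodic arrays of conducting rings and wires are known to produce effective coefficients of negative sign [1], [9], [10]. Milton [11] used hierarchical laminates of such materials to reach any pair of constant real symmetric tensors at a given frequency. Complete descriptions of the attainable responses are known for static diffusion and elasticity with arbitrary contrast [2], [3], and for discrete networks at a given frequency [12]. To our knowledge, the set of all limits of (0.2) has not been determined.

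We prove that **symmetry is the only restriction**. Assume that $k^2$ is not an eigenvalue of the empty cavity, and let $3<q<\infty$ and $q'=q/(q-1)$. A bounded operator $S\colon L^q\to L^{q'}$ is symmetric if and only if there are finite unions of thin wires $K_h$, with $|K_h|\to0$, such that the solutions of (0.2) converge strongly in $L^{q'}$ to $Sf$ for every $f\in L^q$ (Theorem 2.7). Thus every lossless reciprocal medium with a well-posed cavity problem is a limit of perfect conductors in vacuum. The medium may be inhomogeneous, anisotropic, of either sign, or nonlocal. Unrelated media can be prescribed at finitely many frequencies at once, provided none of these is an integer multiple of another.

We also determine the closure, in operator norm, of the set of boundary measurements (Theorem 2.9). Wires confined to an arbitrarily small ball approximate every compact symmetric perturbation of the admittance map. In particular, they can make a given obstacle, located elsewhere, as nearly invisible as we wish.

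The construction uses one wire for each term of a finite rank operator. A wire of radius $r$ has capacity of order $1/\log(1/r)$, so it has no effect on the scalar problem as $r\to0$. For (0.2) it carries standing waves. If its length is suitably tuned near a multiple of $\pi/k$, it changes the solution operator by a term of rank one, with any prescribed real coefficient. We then fold the wire so that its standing wave imitates any prescribed distribution of current.

The sinusoidal current on a thin wire goes back to Pocklington [15]; see [5] for a rigorous study of his equation. The plan of adding elementary interactions one at a time comes from [2], [3], [12]. Tuned thin resonators were used in [4] to cloak obstacles in acoustic waveguides, and cloaking from a distance by active sources was obtained in [8]. The asymptotic analysis we need is proved below.

## 1. Notation and preliminaries

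Let $\Omega\subset\mathbf R^3$ be a bounded connected open set with Lipschitz boundary. All functions and fields are real, $(\cdot,\cdot)$ is the scalar product of $L^2$, and $q\in(3,\infty)$ is fixed. We put
$$\|E\|_X^2=\int\big(|E|^2+|\operatorname{curl}E|^2\big)dx,\qquad a_\lambda(E,\Phi)=\int\big(\operatorname{curl}E\cdot\operatorname{curl}\Phi-\lambda E\cdot\Phi\big)dx .$$
For an open set $U$, we denote by $X(U)$ the closure of $C_0^\infty(U;\mathbf R^3)$ for $\|\cdot\|_X$. Its elements are extended by zero. For the following classical facts see [13], Chapters 3 and 4, and [14].

**Proposition 1.1.** *Let $U$ be a bounded open set with Lipschitz boundary.*

*(i) $X(U)$ consists of the fields of $H(\operatorname{curl};\mathbf R^3)$ which vanish a.e. outside $U$. The analogous statement holds for $H^1_0(U)$.*

*(ii) The space of fields of $X(U)$ which are divergence free in $U$ embeds compactly in $L^2(U)$ and continuously in $H^1_{\rm loc}(U)$.*

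*(iii) The positive spectrum of the self-adjoint operator in $L^2(U)$ associated with $a_0$ on $X(U)$ consists of eigenvalues of finite multiplicity tending to $+\infty$. They are the min-max values of $\|\operatorname{curl}E\|_2^2/\operatorname{dist}_{L^2}(E,\ker\operatorname{curl})^2$ on $X(U)/\ker\operatorname{curl}$.*

We call them the eigenvalues of $U$.

**Definition 1.2.** An *obstacle* is a compact set $K\subset\Omega$, possibly empty, such that $U=\Omega\setminus K$ is connected and has Lipschitz boundary. A frequency $k>0$ is *regular* for $K$ if $\lambda=k^2$ is not an eigenvalue of $U$.

Let $k$ be regular for $K$. For $f\in L^2(\Omega)$ we denote by $R^k_Kf$ the solution of (0.2), that is, the unique $E\in X(U)$ with $a_\lambda(E,\Phi)=(f,\Phi)$ for all $\Phi\in X(U)$. The operator $R_K^k$ is bounded and symmetric on $L^2(\Omega)$.

Let $\mathcal T=H(\operatorname{curl};\Omega)/X(\Omega)$ be the Hilbert space of tangential traces on $\partial\Omega$. For $g\in\mathcal T$ there is a unique field $E_g$ with trace $g$ which vanishes on $K$ and satisfies $a_\lambda(E_g,\Phi)=0$ for all $\Phi\in X(U)$. The *admittance* of $K$ is the bounded symmetric form
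$$Y^k_K(g,g')=a_\lambda(E_g,E_{g'}).$$
It encodes the map from the tangential electric field to the tangential magnetic field on $\partial\Omega$. In its definition, $E_{g'}$ can be replaced by any field with trace $g'$ which vanishes on $K$.

By a *normalized solution* for $K$ at frequency $k$ we mean either $R^k_Kf$ with $\|f\|_q\le1$, or $E_g$ with $\|g\|_{\mathcal T}\le1$.

**Lemma 1.3.** *Every normalized solution can be written in $U$ as $E=A+\nabla\varphi$, where, for every open set $U'\subset\subset U$,*
$$\|A\|_{C^1(U')}+\|\varphi\|_{W^{1,q}(U')}\le C(U').$$
*In particular, these pairs $(A,\varphi)$ are locally bounded in a Hölder norm. The fields $E_g$ are analytic in $U$, and all their derivatives are locally bounded in terms of $\|g\|_{\mathcal T}$.*

**Proof.** A solution of $\operatorname{curl}\operatorname{curl}E=\lambda E$ is divergence free, so it solves the Helmholtz equation. This gives the assertions on $E_g$, for which we take $\varphi=0$.

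If $E=R_K^kf$, let $P$ be the convolution of $f$ with $\cos(k|x|)/(4\pi|x|)$, and let $\varphi=\lambda^{-1}\operatorname{div}P$. Then $P\in W^{2,q}_{\rm loc}$ by the Calderón–Zygmund estimate, and $(\operatorname{curl}\operatorname{curl}-\lambda)(P+\nabla\varphi)=f$. Hence $E-P-\nabla\varphi$ solves the homogeneous equation in $U$. We take $A=E-\nabla\varphi$ and use Morrey's embedding. ∎

**Lemma 1.4.** *If $k$ is regular for two obstacles $K$ and $K'$, then the form $Y^k_K-Y^k_{K'}$ is compact.*

**Proof.** Let $\zeta$ be a smooth function equal to $1$ near $\partial\Omega$ and to $0$ near $K\cup K'$. Let $E$ be the solution for $K$ with trace $g$, and $E'$ the solution for $K'$ with trace $g'$. Then
$$(Y^k_K-Y^k_{K'})(g,g')=a_\lambda(E,\zeta E')-a_\lambda(\zeta E,E')=\int_\Omega\big(\operatorname{curl}E\cdot(\nabla\zeta\times E')-\operatorname{curl}E'\cdot(\nabla\zeta\times E)\big)dx .$$
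The conclusion follows from the interior estimates of Lemma 1.3. ∎

Let $x\colon[0,\ell]\to U$ be a Lipschitz path with $k\ell\in\pi\mathbf N$. For a normalized solution $E=A+\nabla\varphi$ we define
$$J_x(E)=\int_0^\ell\big[\sin(ks)\,A(x(s))\cdot x'(s)-k\cos(ks)\,\varphi(x(s))\big]ds.\tag{1.1}$$
If $\varphi$ is smooth, an integration by parts gives
$$J_x(E)=\int_0^\ell\sin(ks)\,E(x(s))\cdot x'(s)\,ds.\tag{1.2}$$

An *arc* is a smooth injective curve $\gamma\colon[0,\ell]\to U$ with unit speed. We prolong it slightly and choose a smooth positive orthonormal frame $n_1,n_2,\gamma'$ along it. For a small $a\in(0,\ell/2)$, the map
$$\Xi(y,s)=\gamma(s)+y_1n_1(s)+y_2n_2(s)$$
is a diffeomorphism of $\{|y|\le a,\ -2a\le s\le\ell+2a\}$ onto a set $N\subset U$.

**Definition 1.5.** For $|t-\ell|\le a$ and $0<r<a/4$, the *wire* of length $t$ and radius $r$ along $\gamma$ is
$$T=T(t,r)=\Xi\big(\{|y|\le r,\ 0\le s\le t\}\big).$$

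The set $K\cup T$ is again an obstacle.

We shall compute in the coordinates $(y,s)$, writing $(\rho,\theta)$ for the polar coordinates of $y$. A field $E$ is replaced by $D\Xi^{\top}E\circ\Xi$. The curl of the new field is $(\det D\Xi)D\Xi^{-1}(\operatorname{curl}E)\circ\Xi$, and vector products obey the same rule. The matrix $D\Xi$ differs from a rotation by $O(\rho)$. Therefore, computing an integral of $E\cdot\Phi$ as if the coordinates were Cartesian produces an error of at most
$$C\int\rho\,|E|\,|\Phi|,\tag{1.3}$$
and the same holds for the curls.

## 2. The main results

We first study a single wire. The obstacle $K$, the set $U=\Omega\setminus K$ and the arc $\gamma$ are fixed. Constants do not depend on $r$, on $t$, or on the normalized solution considered.

Fix a smooth function $\sigma\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,a/2]$ and to $0$ on $[3a/4,\infty)$. Let $d$ be the distance, in the coordinates $(y,s)$, from the segment $\{0\}\times[0,t]$. We put
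$$L=\int_r^\infty\frac{\sigma(\tau)}{\tau}d\tau=\log\frac1r+O(1),\qquad \chi=\frac1L\int_{\max(d,r)}^\infty\frac{\sigma(\tau)}\tau d\tau .$$
The function $\chi$ is Lipschitz, equals $1$ on $T$, and is supported in the interior of $N$. There it satisfies $\chi\le L^{-1}\log(a/\rho)$ and $|\nabla\chi|\le C/(Ld)$. Hence
$$\|\chi\|_p\le \frac{C_p}L\ \ (p<\infty),\qquad \int\chi^2dy\le\frac C{L^2},\qquad\|\nabla\chi\|_2\le\frac C{\sqrt L},\qquad \|\nabla\chi\|_{L^2(\{s\notin[0,t]\})}\le\frac CL .\tag{2.1}$$
For every Hölder continuous function $w$ we also have
$$\int_{\{\rho>r,\ 0<s<t\}}\frac{\sigma(\rho)^2}{L\rho^2}\,w\,dy\,ds=2\pi\int_0^tw(0,s)\,ds+O(1/L),\tag{2.2}$$
with an error controlled by the Hölder norm of $w$.

Given $V\in H^1(0,t)$, extended by constants beyond the end points, we define
$$\Theta[V]=\sqrt L\,V(s)\nabla\chi\in X(U\setminus T).$$
Then $\|\Theta[V]\|_2\le C\sup|V|$. The curl of $\Theta[V]$ vanishes for $s\notin[0,t]$, while for $0<s<t$ and $\rho>r$
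$$\Theta[V]=-\frac{V\sigma}{\rho\sqrt L}\,e_\rho,\qquad \operatorname{curl}\Theta[V]=-\frac{V'\sigma}{\rho\sqrt L}\,e_\theta.\tag{2.3}$$
For $n=0,1,2,\dots$ we put $\Theta_n=\Theta[\cos(n\pi s/t)]$ and $\lambda_n(t)=(n\pi/t)^2$. By (1.3) and (2.1)–(2.3), $\|\Theta_n\|_X\le C_n$, and $\|\Theta_n\|_2^2=\pi t+O(1/L)$ for $n\ge1$.

**Lemma 2.1.** *For every $\Phi\in X(U\setminus T)$ we have $|a_{\lambda_n(t)}(\Theta_n,\Phi)|\le C_nL^{-1/2}\|\Phi\|_X$.*

**Proof.** We may assume that $\Phi\in C_0^\infty(U\setminus T;\mathbf R^3)$. By (2.1) and (1.3), the region $\{s\notin[0,t]\}$ and the change of coordinates contribute $O(L^{-1/2})\|\Phi\|_X$.

Let $V=\cos(n\pi s/t)$. Since $(\operatorname{curl}\Phi)_\theta=\partial_s\Phi_\rho-\partial_\rho\Phi_s$, what remains is
$$L^{-1/2}\int\big[-V'\sigma\,(\partial_s\Phi_\rho-\partial_\rho\Phi_s)+\lambda_nV\sigma\,\Phi_\rho\big]d\rho\,d\theta\,ds .$$
We integrate by parts, using $V'(0)=V'(t)=0$, $V''=-\lambda_nV$, and $\Phi=0$ for $\rho=r$. The expression becomes
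$$-L^{-1/2}\int V'\sigma'\,\Phi_s\,d\rho\,d\theta\,ds .$$
Since $\sigma'=0$ for $\rho<a/2$, the estimate follows. ∎

The next lemma shows that the fields $\Theta_n$ account for all the spectrum created by the wire.

**Lemma 2.2.** *Let $I\subset(0,\infty)$ be a compact interval containing no eigenvalue of $U$. Let $r_j\to0$, $t_j\to t_*$, and $U_j=U\setminus T(t_j,r_j)$. Let $\Psi_j$ be a linear combination of at most two orthonormal eigenfunctions of $U_j$ with eigenvalues in $I$, and assume $\|\Psi_j\|_2=1$. Then there is $n$ such that $\lambda_n(t_*)\in I$ and $(\Psi_j,\Theta_n)$ does not tend to zero.*

**Proof.** Let $\Phi_j$ be one of the eigenfunctions involved. Along a subsequence its eigenvalue $\Lambda_j$ tends to some $\Lambda\in I$, and $\Phi_j\rightharpoonup\Phi$ in $X(U)$. If $E\in C_0^\infty(U;\mathbf R^3)$, then $(1-\chi)E$ belongs to $X(U_j)$ and tends to $E$ in $X(U)$ by (2.1). Hence $a_\Lambda(\Phi,E)=0$, and so $\Phi=0$. This proves that $\Psi_j\rightharpoonup0$ in $X(U)$.

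By Lemma 2.1, $(\Lambda_j-\lambda_n(t_j))(\Phi_j,\Theta_n)\to0$. Thus $(\Psi_j,\Theta_n)\to0$ whenever $\lambda_n(t_*)\notin I$. If the lemma is false, the same holds for every $n$. Bounded sets of $H^1(0,1)$ are relatively compact in $C[0,1]$, where cosine polynomials are dense. Consequently
$$(\Psi_j,\Theta[V_j])\to0\quad\text{whenever }\|V_j\|_{H^1(0,t_j)}\text{ is bounded}.\tag{2.4}$$

Write $\Psi_j=B_j+\nabla u_j$, with $u_j\in H^1_0(U)$ and $\operatorname{div}B_j=0$ in $U$. The sequence $u_j$ is bounded in $H^1_0(U)$, and $B_j\rightharpoonup0$ in $X(U)$. By Proposition 1.1(ii), $B_j\to0$ in $L^2(U)$ and $B_j$ is bounded in $H^1(N)$.

For $w\in H^1(N)$, let $\bar w(s)$ be the mean of $w(\cdot,s)$ on the disc $\{|y|\le r_j\}$. Integrating the radial derivative of the circular means and using the Cauchy–Schwarz inequality, we obtain
$$\int_0^{t_j}\bar w^2\,ds\le CL\,\|w\|_{H^1(N)}^2 .\tag{2.5}$$
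Let $v_j=\bar u_j$ on $(0,t_j)$, extended by constants. On the wire $T$ we have $\nabla u_j=-B_j$, so $-v_j'$ is the mean of the $s$-component of $B_j$. By (2.5), the functions $V_j=v_j/\sqrt L$ are bounded in $H^1(0,t_j)$.

Jensen's inequality and the Poincaré inequality on discs give
$$\|\nabla(u_j-v_j)\|_{L^2(T)}+r_j^{-1}\|u_j-v_j\|_{L^2(T)}\le C\|B_j\|_{L^2(T)}\to0 .$$
Reflect $(u_j-v_j)|_T$ evenly across the two ends and the lateral surface of $T$. Then multiply by a cut-off function which equals $1$ on $T$, is supported within distance $r_j/2$ of $T$, and has gradient $O(1/r_j)$. We obtain functions $z_j\to0$ in $H^1_0(U)$ with $z_j=u_j-v_j$ on $T$.

It follows that $u_j-v_j\chi-z_j\in H^1_0(U_j)$. Its gradient is orthogonal to $\Psi_j$, because the eigenvalues are positive. Therefore
$$1=(\Psi_j,B_j)+(\Psi_j,\nabla u_j)=(\Psi_j,\Theta[V_j])+(\Psi_j,\chi\nabla v_j)+o(1).$$
By (2.1), $\|\chi\nabla v_j\|_2^2\le CL^{-2}\|v_j'\|_2^2\le C/L$. This contradicts (2.4). ∎

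**Lemma 2.3.** *Let $k$ be regular for $K$ and let $\lambda=k^2$. There are $\delta,\eta>0$ such that the following holds for $I=[\lambda-\delta,\lambda+\delta]$, for $|t-\ell|\le\eta$, and for all small $r$.*

*(i) If $k\ell\notin\pi\mathbf N$, then $U\setminus T$ has no eigenvalue in $I$.*

*(ii) If $k\ell=m\pi$, then $U\setminus T$ has exactly one eigenvalue $\Lambda=\Lambda(t,r)$ in $I$. It is simple, it is continuous in $t$, and it has an eigenfunction $\Psi$ such that*
$$|\Lambda-\lambda_m(t)|+\|\Psi-\Theta_m\|_X\le CL^{-1/2}.$$

**Proof.** Choose $\delta$ so that $I\subset(0,\infty)$ contains no eigenvalue of $U$ and no number $\lambda_n(\ell)$ different from $\lambda$. Then choose $\eta$ so that, for $|t-\ell|\le\eta$, we have $\lambda_n(t)\notin I$ when $\lambda_n(\ell)\ne\lambda$, and $|\lambda_m(t)-\lambda|\le\delta/2$ in case (ii).

Lemma 2.2 gives (i). In case (ii) it shows that the spectral subspace of $I$ has dimension at most one for small $r$. Otherwise two eigenfunctions could be combined into a unit field orthogonal to $\Theta_m$.

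Let $\varpi$ be the spectral measure of $\Theta_m$ for the operator in $U\setminus T$. Lemma 2.1 means that
$$\int\frac{(\xi-\lambda_m(t))^2}{1+\xi}\,d\varpi(\xi)\le \frac CL .$$
For $\xi\notin I$ the integrand is at least $c(1+\xi)$, with $c>0$. Hence the spectral projection $\Psi$ of $\Theta_m$ corresponding to $I$ satisfies $\|\Psi-\Theta_m\|_X^2\le C/L$. In particular $\|\Psi\|_2$ is bounded away from zero, and the same integral yields $|\Lambda-\lambda_m(t)|^2\le C/L$.

Finally, fix $r$ and let $t\to t_0$. The domain $U\setminus T(t,r)$ is the image of $U\setminus T(t_0,r)$ under a diffeomorphism $(y,s)\mapsto(y,s+(t-t_0)\beta(y,s))$. Here $\beta$ is smooth, is supported in $N$, and equals $s/t_0$ on $T(t_0,r)$. These maps tend to the identity in $C^1$, so every min-max value in Proposition 1.1(iii) is continuous in $t$. Since $\Lambda$ is the only eigenvalue in $I$ and lies in its interior, it is continuous too. ∎

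Let $E,E'$ be normalized solutions for $K$ at frequency $k$, both of the same type. If $k$ is also regular for $K\cup T$, we measure the effect of the wire by
$$\mathcal D^k_T(E,E')=\begin{cases}\big((R^k_{K\cup T}-R^k_K)f,f'\big)&\text{if }E=R_K^kf,\ E'=R^k_Kf',\\[2pt] -\big(Y^k_{K\cup T}-Y^k_K\big)(g,g')&\text{if }E=E_g,\ E'=E_{g'}.\end{cases}$$

**Proposition 2.4.** *Let $k$ be regular for $K$.*

*(i) Assume $k\ell\notin\pi\mathbf N$. As $r\to0$ and $t\to\ell$, the frequency $k$ is eventually regular for $K\cup T$, and $\mathcal D^k_T\to0$.*

*(ii) Assume $k\ell\in\pi\mathbf N$, and let $c\ne0$. There are lengths $t(r)\to\ell$ such that, for $T=T(t(r),r)$ and small $r$, the frequency $k$ is regular for $K\cup T$, and*
$$\mathcal D^k_T(E,E')\to c\,J_\gamma(E)\,J_\gamma(E')\qquad\text{as }r\to0 .$$

*Both limits are uniform over normalized solutions.*

**Proof.** In case (ii), let $k\ell=m\pi$. Since $\lambda_m(\ell+\eta)<\lambda<\lambda_m(\ell-\eta)$, Lemma 2.3 and the intermediate value theorem provide, for small $r$, a length $t=t(r)$ such that
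$$\Lambda(t,r)-\lambda=\frac{4\pi k^2}{c\,\ell L}.\tag{2.6}$$
Then $\lambda_m(t)\to\lambda$, so that $t\to\ell$. In both cases $k$ is regular for $K\cup T$, by Lemma 2.3.

For $E=A+\nabla\varphi$ we define
$$Z=\chi A+\nabla(\chi\varphi)=\chi E+\varphi\nabla\chi ,$$
and we define $Z'$ from $E'$ in the same way. Then $Z\in X(U)$ and $Z=E$ on $T$. By Lemma 1.3 and (2.1),
$$\|Z-\varphi\nabla\chi\|_2+\|\operatorname{curl}Z-\nabla\chi\times A\|_2\le \frac CL,\qquad\|Z\|_X\le \frac C{\sqrt L}.\tag{2.7}$$

Let $\tilde E$ be the solution for $K\cup T$ with the same datum as $E$. Then $\tilde E-E\in X(U)$, and $a_\lambda(\tilde E-E,\cdot)$ vanishes on $X(U\setminus T)$. We claim that
$$\mathcal D^k_T(E,E')=a_\lambda(\tilde E-E,Z').\tag{2.8}$$
For volume sources, $(\tilde E-E,f')=a_\lambda(\tilde E-E,E')$, and $E'-Z'\in X(U\setminus T)$, which gives (2.8). For boundary data, $E'-Z'$ has trace $g'$ and vanishes on $K\cup T$. So the difference of the admittances is $a_\lambda(\tilde E-E,E'-Z')$. Since now $a_\lambda(\tilde E-E,E')=0$, we obtain (2.8) again.

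The field $W=\tilde E-E+Z$ belongs to $X(U\setminus T)$ and satisfies $a_\lambda(W,\Phi)=a_\lambda(Z,\Phi)$ for all $\Phi$ in that space. By (2.7) and (2.8),
$$\mathcal D^k_T(E,E')=a_\lambda(W,Z')+O(1/L).$$
The function $(1+\xi)/|\xi-\lambda|$ is bounded on $[0,\infty)\setminus I$. In case (i) the spectral theorem therefore gives $\|W\|_X\le C\|Z\|_X$, and so $\mathcal D^k_T=O(1/L)$. In case (ii) the same bound holds for the component of $W$ orthogonal to $\Psi$, and we get
$$\mathcal D^k_T(E,E')=\frac{a_\lambda(Z,\Psi)\,a_\lambda(Z',\Psi)}{(\Lambda-\lambda)\,\|\Psi\|_2^2}+O(1/L).\tag{2.9}$$

It remains to compute the numerator. Let $V=\cos(m\pi s/t)$. By Lemma 2.3 and (2.7) we may replace $\Psi$ by $\Theta_m$. Using (1.3), (2.1)–(2.3) and the identity $(e_\rho\times A)\cdot e_\theta=-A_s$, we find
$$\begin{aligned}\sqrt L\,a_\lambda(Z,\Psi)&=\sqrt L\int\big[(\nabla\chi\times A)\cdot\operatorname{curl}\Theta_m-\lambda\varphi\nabla\chi\cdot\Theta_m\big]dx+o(1)\\&=-2\pi\int_0^t\big[V'A(\gamma)\cdot\gamma'+\lambda V\varphi(\gamma)\big]ds+o(1)\\&=2\pi k\,J_\gamma(E)+o(1).\end{aligned}$$
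The errors are uniform by Lemma 1.3. Since $\|\Psi\|_2^2\to\pi\ell$, the conclusion follows from (2.6) and (2.9). ∎

We now show that a single arc can imitate any smooth current.

**Lemma 2.5.** *Let $k$ be regular for $K$, let $D\subset U$ be open and connected, and let $b\in C_0^\infty(D;\mathbf R^3)$. Given $\varepsilon>0$ and $M\in\mathbf N$, there are $c>0$ and an arc $\gamma$ in $D$, of length $m\pi/k$ with $m\equiv1\pmod M$, such that*
$$|c\,J_\gamma(E)-(E,b)|\le\varepsilon$$
*for every normalized solution $E$.*

**Proof.** We say that a functional is *attainable* if it is a limit, uniformly over normalized solutions, of functionals $cJ_x$. Here $c>0$, and $x$ is a $1$-Lipschitz path in $D$ whose duration is a multiple of $2\pi/k$.

Let $z\in D$, and let $e$ be a vector such that $k|e|\le1$ and the segment $[z,z+2e]$ lies in $D$. Denote by $J_{z,e}$ the functional of the loop
$$x(s)=z+(1-\cos ks)\,e,\qquad0\le s\le2\pi/k .$$
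Every finite sum $\sum c_iJ_{z_i,e_i}$ with $c_i>0$ is attainable. Indeed, we run through the $i$-th loop $\lfloor hc_i\rfloor$ times, and join consecutive base points by fixed $1$-Lipschitz paths whose durations are multiples of $2\pi/k$. We then divide the resulting functional by $h$ and let $h\to\infty$.

By Lemma 1.3, $J_{z,e}$ is continuous in $(z,e)$, uniformly over normalized solutions, and $J_{z,0}=0$. Taking Riemann sums, we see that $\tau^{-1}\int J_{z,\tau b(z)}\,dz$ is attainable for small $\tau>0$. By (1.2),
$$\frac1\tau\int J_{z,\tau b(z)}(E)\,dz=\int_0^{2\pi}\sin^2\theta\int E\big(z+\tau(1-\cos\theta)b(z)\big)\cdot b(z)\,dz\,d\theta=(E,b_\tau).$$
The last equality defines $b_\tau$ through the change of variables $z\mapsto z+\tau(1-\cos\theta)b(z)$. The formula is first obtained for smooth $\varphi$, and extends to $\varphi\in W^{1,q}_{\rm loc}$ by mollification. As $\tau\to0$, we have $b_\tau\to\pi b$ uniformly, with supports in a fixed compact subset of $D$. Hence $E\mapsto(E,b)$ is attainable.

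Fix $c$ and $x$ which approximate this functional within $\varepsilon/2$. Letting $x$ rest at its end point for a multiple of $\pi/k$ does not change (1.1). So we may assume that its duration is $\ell=m\pi/k$, with $m\equiv1\pmod M$.

Finally, $x$ is a uniform limit of arcs $\gamma_j\colon[0,\ell]\to D$. To construct them, divide $[0,\ell]$ into $j$ equal intervals. On each interval, replace $x$ by two segments with the same end points and with total length $\ell/j$. Move the vertices slightly into general position, so that the polygon becomes simple. Then round the corners and restore the length at the final end.

We have $\gamma_j'\rightharpoonup x'$ weakly$^*$ in $L^\infty$. The pairs $(A,\varphi)$ are locally bounded and equicontinuous, so $J_{\gamma_j}\to J_x$ uniformly over normalized solutions. ∎

From now on we fix frequencies $k_1,\dots,k_J>0$ such that
$$k_j/k_i\notin\mathbf N\qquad\text{for }i\ne j.\tag{2.10}$$
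For a single frequency this is no restriction. We call an obstacle *admissible* if all these frequencies are regular for it.

**Proposition 2.6.** *Let $K$ be admissible, let $D\subset\Omega\setminus K$ be open and connected, and let $b\in C_0^\infty(D;\mathbf R^3)$. Fix $c\in\mathbf R\setminus\{0\}$, an index $i$, and $\varepsilon>0$. There is a wire $T\subset D$, with $|T|<\varepsilon$, such that $K\cup T$ is admissible and*
$$\big|\mathcal D_T^{k_i}(E,E')-c\,(E,b)(E',b)\big|\le\varepsilon,\qquad\big|\mathcal D_T^{k_j}(E,E')\big|\le\varepsilon\quad(j\ne i),$$
*for all normalized solutions at the corresponding frequencies.*

**Proof.** Let $M$ be a common multiple of the denominators of those ratios $k_j/k_i$ which are rational. Apply Lemma 2.5 at the frequency $k_i$. It gives an arc $\gamma$ and a number $c_0$ such that $c_0J_\gamma(E)$ is uniformly as close as we wish to $(E,b)$.

By (2.10) and $m\equiv1\pmod M$, we have $k_j\ell=m\pi k_j/k_i\notin\pi\mathbf N$ for $j\neq i$. We now apply Proposition 2.4(ii) at $k_i$, with coefficient $c\,c_0^2$, and Proposition 2.4(i) at the other frequencies. It is enough to take $r$ small. ∎

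We can now describe all the limits of problem (0.2).

**Theorem 2.7.** *Assume that the empty obstacle is admissible. Let $S_1,\dots,S_J$ be bounded linear operators from $L^q(\Omega;\mathbf R^3)$ to $L^{q'}(\Omega;\mathbf R^3)$. The following conditions are equivalent.*

*(a) Each $S_i$ is symmetric, that is, $(S_if,f')=(f,S_if')$ for all $f,f'\in L^q$.*

*(b) There are admissible obstacles $K_h$ such that $R^{k_i}_{K_h}f\to S_if$ strongly in $L^{q'}$, for every $i$ and every $f\in L^q$.*

*(c) Condition (b) holds with each $K_h$ a finite union of disjoint wires, and with $|K_h|\to0$.*

**Proof.** The implications (c)⇒(b)⇒(a) are immediate. Assume (a).

Let $\Pi_h$ be the operator which replaces a field by its mean on each set $Q\cap\Omega$, where $Q$ runs over a grid of cubes of side $1/h$. These operators are contractions in $L^q$ and in $L^{q'}$, and converge strongly to the identity. Hence
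$$S_{i,h}=\Pi_h\,(S_i-R_\emptyset^{k_i})\,\Pi_h$$
converges strongly to $S_i-R^{k_i}_\emptyset$. It suffices to construct, for each $h$, an admissible union of wires $K_h$ with $|K_h|\le1/h$ and
$$\big\|R^{k_i}_{K_h}-R^{k_i}_\emptyset-S_{i,h}\big\|_{L^q\to L^{q'}}\le1/h\qquad\text{for every }i.\tag{2.11}$$

Each $S_{i,h}$ is symmetric and has finite rank. Its bilinear form is therefore a finite sum of terms $c\,(f,w)(f',w)$, with $c\ne0$ and $w\in L^\infty$. We list these terms, for all $i$, and add one wire for each of them.

Suppose that $K$ is the union of the wires already placed, and that the next term belongs to the frequency $k_i$. Given $\varepsilon>0$, choose $\tilde w\in C_0^\infty(\Omega\setminus K;\mathbf R^3)$ with
$$\|w-\tilde w\|_{q'}\le\|w\|_\infty|K|^{1/q'}+\varepsilon ,$$
and put $b=\operatorname{curl}\operatorname{curl}\tilde w-k_i^2\tilde w$. Then $R_K^{k_i}b=\tilde w$, so that $(R^{k_i}_Kf,b)=(f,\tilde w)$.

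Apply Proposition 2.6 with $D=\Omega\setminus K$. The new wire has volume less than $\varepsilon$. Up to an error $\varepsilon$ in norm, it adds the form $c\,(f,\tilde w)(f',\tilde w)$ at the frequency $k_i$ and changes nothing at the other frequencies.

The list of terms is finite and does not depend on $\varepsilon$. Therefore the total volume and the total error tend to zero with $\varepsilon$, and (2.11) holds when $\varepsilon$ is small. ∎

**Corollary 2.8.** *Let $k$ be regular for the empty obstacle. Let $\epsilon(x)$ and $\mu(x)$ be real symmetric matrices, with $\epsilon,\mu^{-1}\in L^\infty(\Omega)$ and with no condition on their signs. Assume that*
$$\operatorname{curl}(\mu^{-1}\operatorname{curl}E)-k^2\epsilon E=f,\qquad E\in X(\Omega),$$
*has a unique solution for every $f\in L^2$. Then there are finite unions of wires $K_h$, with $|K_h|\to0$, such that $R^k_{K_h}f\to E$ in $L^{q'}$ for every $f\in L^q$.*

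**Proof.** The map $f\mapsto E$ is symmetric, and it is bounded on $L^2$ by the closed graph theorem. We apply Theorem 2.7. ∎

For example, the hypothesis holds for the medium of negative index $\epsilon=\mu=-\mathrm{Id}$.

For boundary measurements the convergence holds in norm, and the wires can be placed wherever we like.

**Theorem 2.9.** *Let $K_0$ be an admissible obstacle and let $D$ be any nonempty open subset of $\Omega\setminus K_0$. Consider the $J$-tuples*
$$\big(Y^{k_1}_{K},\dots,Y^{k_J}_{K}\big),$$
*where $K$ is admissible and is obtained by adding to $K_0$ finitely many disjoint wires contained in $D$. Their closure in norm is the set of all $J$-tuples*
$$\big(Y^{k_1}_{K_0}+C_1,\dots,Y^{k_J}_{K_0}+C_J\big),$$
*where $C_1,\dots,C_J$ are compact symmetric forms on $\mathcal T$. The total volume of the wires can be taken arbitrarily small.*

**Proof.** One inclusion follows from Lemma 1.4. For the other, we may assume by the spectral theorem that each $C_i$ is a finite sum of terms $-c\,l(g)\,l(g')$, with $c\ne0$ and $l\in\mathcal T'$. We choose disjoint balls in $D$, one for each term, and place one wire in each ball.

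Let $K$ be the obstacle built so far. Let $B$ be the ball assigned to the next term, which belongs to the frequency $k_i$, and let $E_g$ denote the solutions for $K$ at that frequency.

The functionals $g\mapsto(E_g,b)$, with $b\in C_0^\infty(B;\mathbf R^3)$, are dense in $\mathcal T'$. Indeed, if they all vanish at $g$, then $E_g=0$ in $B$. Since $E_g$ is analytic in the connected set $\Omega\setminus K$, it vanishes identically, and so $g=0$.

We may thus choose $b$ so that $g\mapsto(E_g,b)$ is as close as we wish to $l$. Proposition 2.6 then gives a wire in $B$, of arbitrarily small volume, which adds the required term to $Y_K^{k_i}$ and leaves the other admittances unchanged, up to arbitrarily small errors in norm. The construction ends after finitely many steps. ∎

**Corollary 2.10.** *Let $K_0$ and $K_1$ be admissible obstacles, let $D\subset\Omega\setminus K_0$ be any ball, and let $\varepsilon>0$. There is a finite union of wires $W\subset D$ such that $K_0\cup W$ is admissible and*
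$$\big\|Y^{k_i}_{K_0\cup W}-Y^{k_i}_{K_1}\big\|<\varepsilon\qquad\text{for every }i.$$

**Proof.** By Lemma 1.4 we can take $C_i=Y^{k_i}_{K_1}-Y^{k_i}_{K_0}$ in Theorem 2.9. ∎

When $K_1=\emptyset$, the wires hide $K_0$ from all boundary measurements, up to the error $\varepsilon$. They neither surround it nor use any source of energy.

**Remark 2.11.** In Theorem 2.7 the space $L^{q'}$ cannot be replaced by $L^2$. If $E_h=R^k_{K_h}f$ is bounded in $L^2$, the identity
$$\|\operatorname{curl}E_h\|_2^2=k^2\|E_h\|_2^2+(f,E_h)$$
forces its limit to belong to $X(\Omega)$. This already fails when $S$ is the identity and $f\notin X(\Omega)$.

The construction is resonant, and it gives no useful bound on the number, length or radius of the wires. We claim nothing for $k=0$, for intervals of frequencies, or for frequencies which violate (2.10).
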